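\documentclass[leqno]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{thm}[subsection]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{condition}[subsection]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\id}{{\rm id}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title{On the leading terms of $p$-adic iterated integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective curve with non-hyperelliptic reduction over the Witt vectors of a perfect field of odd characteristic $p$. We show that the equations of its canonical model modulo $p^N$ can be read off from the $p$-divisibility of Frobenius on iterated integrals of length at most $p^{2N+2}$. Thus an explicit truncation of the de Rham fundamental group, taken modulo $p^N$, determines $X$ modulo $p^N$. For $p\geq 11$, length $p$ determines the special fibre. The same holds in positive genus with at least three punctures. We also show that the sharpness of the known lower bound for the valuations of $p$-adic multiple zeta values is governed by the residue of the weight modulo $p$, and that at most $4\log_2p$ residues are exceptional.
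\end{abstract}

\maketitle

\section*{Introduction}
Over the complex numbers, iterated integrals remember the curve on which they are taken: by Hain and Pulte \cite{H,P}, the mixed Hodge structure on a truncated group ring of the fundamental group determines a compact Riemann surface. For a curve over the Witt vectors $W$, the corresponding object is the de Rham fundamental group with its Hodge filtration and its Frobenius, on which the theory of Coleman integration is built \cite{Bes,V}. Chatzistamatiou \cite{Ch} developed this theory over $W$. On the projective line he proved that integrals of length $m$ lie in the ideal $p^{[m]}$ generated by the $p^j/j!$ with $j\geq m$. For multiple zeta values this was also found by Akagi, Hirose and Yasuda \cite{AHY}. The ideal $p^{[m]}$ is the one in Mazur's estimates for crystalline cohomology \cite{Maz}, and it is larger than $(p^m)$ as soon as $m\geq p$.

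In this paper we show that this loss is unavoidable, and that the terms responsible for it determine the curve. Let $p$ be odd, and let $X$ be a smooth projective curve over $W$ with an \'etale divisor $D$. Suppose that $D$ is empty and the special fibre is non-hyperelliptic of genus at least $3$, or that the genus is positive and $\deg D\geq 3$. Let $V$ be the module of logarithmic $1$-forms. If $m$ is a power of $p$, the Frobenius $\varphi$ is divisible by $p^m/m!$ on the iterated integrals $V^{\otimes m}$, and we write $\varphi_m$ for the quotient. For quadrics, our main theorem reads as follows. Let $q=p^N$ and $m>2q^2$. Then $\sum_i\eta_i\eta_i'\equiv 0$ modulo $p^N$, as a quadratic differential, if and only if
$$
\varphi_m\Big(\sum_i \omega^{\otimes (q-1)}\otimes\eta_i\otimes\omega^{\otimes (q-1)}\otimes\eta_i'\otimes w\Big)\equiv 0 \pmod{p^N}
$$
for all $\omega\in V\setminus pV$ and $w\in V^{\otimes(m-2q)}$. Theorem \ref{thm-equations} treats equations of any degree. It implies that the fundamental group truncated at length $p^{2N+2}$, with its divided Frobenius modulo $p^N$, determines $X$ modulo $p^N$ (Theorem \ref{thm-torelli}). For $N=1$ and $p\geq 11$, length $p$ suffices. These lengths depend neither on the curve nor on the residue field, which may be algebraically closed.

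The closest result known to us is Mochizuki's theorem that a hyperbolic curve over a $p$-adic field is determined by the Galois action on its pro-$p$ fundamental group \cite{Mo}. He also recovers the canonical model by showing that the relations among differentials are preserved, but his proof works with infinite towers of coverings. The point of our theorem is that it holds at an explicit finite length and to a finite precision. The main tool is a refinement of the lattice in a Frobenius pullback used in the proof of \cite[Theorem~5.3]{Ch}. It shows that $\varphi_m(\omega_1\otimes\dots\otimes\omega_m)$ is governed modulo $p$ by the class $\kappa^{m/p}\omega_1\cdots\omega_m\in H^1(\OO)$, where $\kappa$ is the obstruction to lifting Frobenius. Thus $\kappa$ plays the part of the Kodaira--Spencer class in the method of Carlson and Griffiths \cite{CG}.

Section \ref{section-integrals} fixes the notation. In Section \ref{section-obstruction} we prove that multiplication by $\kappa^{m/p}$ is injective in a large range, and in Section \ref{section-lattice} we compute the leading term of Frobenius. The two theorems are proved in Section \ref{section-main}. We do not treat $p=2$, ramified bases or hyperelliptic reduction of a projective curve. We also do not prove that every isomorphism of truncated fundamental groups is induced by an isomorphism of pointed curves.

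Section \ref{section-mzv} applies the same analysis to $\PP^1\setminus\{0,1,\infty\}$. Let $n$ be a weight with $p^{[n+1]}\neq p^{[n]}$, and let $r$ be its residue modulo $p$. We prove that the $p$-adic multiple zeta values of weight $n$ generate $p^{[n]}$ if and only if those of weight $r$ generate $(p^r)$. This holds for $r=0$ and for $r\geq 4\log_2p$, and fails for $r=1,2,4$ (Theorem \ref{thm-mzv}). In small fixed weights, Matsusaka \cite{Mat} and Bachmann \cite{Ba} have recently proved the corresponding non-vanishing modulo $p$ for infinitely many primes. Our statement holds for every odd prime, but it does not settle whether a given $\zeta_p(2j+1)$ is non-zero.

\section{Frobenius on iterated integrals}\label{section-integrals}

\subsection{}\label{subsection-setup}
Throughout, $p$ is an odd prime and $k$ is a perfect field of characteristic $p$. We write $W=W(k)$, $W_N=W/p^N$, $\sigma$ for the Frobenius of $W$, and $\ord$ for the valuation with $\ord(p)=1$. For a $W$-module $M$ we set $M^{\sigma}=M\otimes_{W,\sigma}W$. By a power of $p$ we mean one of $p,p^2,\dots$.

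Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $W$. Let $D$ be a possibly empty sum of disjoint sections, and let $x\in X(W)$ be disjoint from $D$. A subscript $0$ denotes reduction modulo $p$, and $\hat X$ is the $p$-adic completion. We set
$$
L=\Omega^1_{X/W}(\log D),\qquad d=\deg L,\qquad V=H^0(X,L),
$$
and assume $d>0$. The module $V$ is free, and $V/pV=H^0(X_0,L_0)$. All multiplication maps $V^{\otimes a}\to H^0(X,L^a)$ are denoted by $\mu$.

\subsection{}
Let $\hat{\mc{U}}_m$ be the category of connections on $\hat X$, with logarithmic poles along $D$, that admit a filtration with $m+1$ graded pieces, each a sum of copies of $(\OO,d)$. The fibre functor $x^*$ on $\hat{\mc{U}}_m$ is represented by a pair $(E_m,e_m)$. For $D\neq\emptyset$ this is \cite[Proposition~1.4]{Ch}. For $D=\emptyset$ it follows from \cite[Corollary~1.7, Lemma~4.1]{Ch}, applied to a divisor consisting of one section. Hence
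$$
\Lambda_m:={\rm End}(x^*_{\mid\hat{\mc{U}}_m})\cong x^*E_m
$$
is a $W$-algebra that is free of finite rank. It is the group algebra of the de Rham fundamental group, truncated at length $m$. The action on $x^*\OO$ gives an augmentation, whose kernel we denote by $I$. We set $H_m=\Hom_W(\Lambda_m,W)$.

\begin{lemma}\label{lemma-splitting}
Let $0\to\OO_{X_0}\to\mc{N}\to\OO_{X_0}\to 0$ be an extension of trivial logarithmic connections on $X_0$. Let $E\in\hat{\mc{U}}_m$, $u\in x^*E$, and let $\pi:E\to\mc{N}$ be horizontal. If $\pi(\Lambda_m u)$ is a line in $x_0^*\mc{N}$ that maps onto the fibre of the quotient, then the extension splits.
\begin{proof}
Let $f:E_m\to E$ be the morphism with $e_m\mapsto u$. The vector bundles underlying $E_m/p$ and $\mc{N}$ are semistable of degree $0$. Therefore the image of $\pi\circ f$ is a subbundle of degree $0$. It is horizontal, and its fibre at $x_0$ is $\pi(\Lambda_m u)$. So it is a line bundle that maps isomorphically onto the quotient.
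\end{proof}
\end{lemma}

\subsection{}\label{subsection-T}
Let $T$ be the tensor algebra of $V^{\vee}$ modulo terms of degree $>m$, and let $\theta\in V\otimes V^{\vee}$ be the identity. We define
$$
\mc{T}=(\OO_{\hat X}\otimes T,\ \nabla=d+\theta)\in\hat{\mc{U}}_m,
$$
where $\theta$ acts by left multiplication. Right multiplications are endomorphisms of $\mc{T}$. Hence $\lambda\mapsto\lambda\cdot 1$ is a homomorphism of augmented algebras $\chi:\Lambda_m\to T$.

The map $\chi$ is surjective. To see this, it suffices to show that $I\to V^{\vee}$ is onto. If $\omega\in V$ vanishes modulo $p$ on the image of $I$, then the extension on $X_0$ defined by $\omega$ splits by Lemma \ref{lemma-splitting}. So $\omega$ is, modulo $p$, the differential of a global function, and $\omega\in pV$.

By means of $\chi$ we regard $\bigoplus_{i\leq m}V^{\otimes i}=T^{\vee}$ as a direct summand of $H_m$. The element $\omega_1\otimes\dots\otimes\omega_i$ is the iterated integral of $\omega_1,\dots,\omega_i$, and $V^{\otimes i}$ is the last step of the Hodge filtration on integrals of length at most $i$. We have
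\begin{equation}\label{equation-top-degree}
(\omega_1\otimes\dots\otimes\omega_m)(\lambda_1\cdots\lambda_m)=\omega_1(\lambda_1)\cdots\omega_m(\lambda_m)\qquad\text{for $\lambda_1,\dots,\lambda_m\in I$.}
\end{equation}

\subsection{}\label{subsection-frobenius}
We recall the Frobenius pullback $F$ on $\hat{\mc{U}}_m$ from \cite[\S2.3, \S3.1]{Ch}. Choose a finite affine open covering $\{U_i\}$ of $\hat X$, with \'etale coordinates and with lifts $\phi_i$ of the absolute Frobenius that raise the ideal of $D$ to its $p$-th power. We may assume that $U_{ij}=U_i\cap U_j$ does not meet $D$ for $i\neq j$. We may also assume that $x_0\in U_0$ and $\phi_0\circ x=x\circ\sigma$. Then $F(E)$ is obtained by gluing the $\phi_i^*E$ along
\begin{equation}\label{equation-taylor}
\phi_i^*(y)\mapsto\sum_{n\geq 0}\frac{(\phi_i^*t-\phi_j^*t)^n}{n!}\,\phi_j^*(\nabla_{\partial_t}^ny),
\end{equation}
where $t$ is a coordinate on $U_{ij}$, and $\phi_0$ identifies $x^*F(E)$ with $(x^*E)^{\sigma}$.

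Letting $\lambda\in\Lambda_m$ act on $x^*F(E)$, we obtain a homomorphism $\Lambda_m\to\Lambda_m^{\sigma}$, which does not depend on the choices. Its dual is the $\sigma$-linear Frobenius $\varphi:H_m\to H_m$. For $v\in T^{\vee}$ this means
\begin{equation}\label{equation-phi}
\varphi(v)(\lambda)=v^{\sigma}(\lambda\cdot 1),\qquad\text{where $1\in T^{\sigma}=x^*F(\mc{T})$.}
\end{equation}

\section{The obstruction to lifting Frobenius}\label{section-obstruction}

\subsection{}
The pullback of $L_0$ by the absolute Frobenius is $L_0^p$. If $p$ divides $n$, then $L_0^{n}$ has a canonical connection $d$, whose horizontal sections are the $p$-th powers. As in \cite{DI}, the lifts $\phi_i$ define sections
$$
\zeta_i\in\Gamma(U_i,L_0^{-p}\otimes L_0),\qquad\kappa_{ij}\in\Gamma(U_{ij},L_0^{-p})
$$
by $\zeta_i\cdot(dt)^p=d(\phi_i^*t)/p$ and $\kappa_{ij}\cdot(dt)^p=(\phi_i^*t-\phi_j^*t)/p$. They satisfy $d\kappa_{ij}=\zeta_i-\zeta_j$. The form $\zeta_i\cdot(dt)^p$ differs from $t^{p-1}dt$ by an exact form, so it is not the differential of a rational function.

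For a power $m$ of $p$, the $\kappa_{ij}^{m/p}$ form a cocycle. We denote its class by $\kappa^{m/p}\in H^1(X_0,L_0^{-m})$. The next lemma elaborates on Raynaud's proof that $\kappa\neq 0$ \cite{R}.

\begin{lemma}\label{lemma-raynaud}
Let $m$ be a power of $p$, and let $Z$ be an effective divisor on $X_0$ with $2\deg Z<(m-m/p)d$. Then $\kappa^{m/p}$ has non-zero image in $H^1(X_0,L_0^{-m}(Z))$.
\begin{proof}
Suppose that $\kappa_{ij}^{m/p}=u_i-u_j$ with $u_i\in\Gamma(U_i,L_0^{-m}(Z))$. Then $du_i$ is a section of $L_0^{1-m}(2Z)$, which has negative degree.

If $m=p$, the $\zeta_i-du_i$ glue to a global section of this bundle. Hence $\zeta_i=du_i$, which is impossible. If $m>p$, then $d(\kappa_{ij}^{m/p})=0$, so the $du_i$ glue and therefore vanish. Thus $u_i$ is the $p$-th power of a section $u_i'$ of $L_0^{-m/p}(\lfloor Z/p\rfloor)$, and $\kappa_{ij}^{m/p^2}=u_i'-u_j'$. This contradicts the lemma for $m/p$ and $\lfloor Z/p\rfloor$, and we conclude by induction.
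\end{proof}
\end{lemma}

\begin{condition}\label{condition-curve}
Either $D=\emptyset$ and $X_0$ is geometrically non-hyperelliptic of genus $g\geq 3$, or $g\geq 1$ and $\deg D\geq 3$.
\end{condition}

Under this condition $L_0$ is very ample, and $V^{\otimes n}\to H^0(X_0,L_0^n)$ is surjective for all $n$. In the first case this is Noether's theorem, which holds in all characteristics \cite{SD}. In the second case $d\geq 2g+1$, and we refer to \cite{Mu}.

\begin{proposition}\label{proposition-nondegenerate}
Assume Condition \ref{condition-curve}. Let $m$ be a power of $p$, let $0\leq 2b<m-m/p$, and let $s\in H^0(X_0,L_0^b)$ be non-zero. Then there is $w\in V^{\otimes(m-b)}$ such that
$$
\kappa^{m/p}\cdot s\cdot\mu(w)\neq 0\quad\text{in $H^1(X_0,\OO_{X_0})$.}
$$
\begin{proof}
Set $n=m-b$, so that $n\geq 3$, and write $\Omega=\Omega^1_{X_0}$. Lemma \ref{lemma-raynaud}, applied to the divisor of $s$, gives $\kappa^{m/p}s\neq 0$ in $H^1(L_0^{-n})$. By Serre duality and the surjectivity of $V^{\otimes n}\to H^0(L_0^n)$, it remains to show that
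$$
H^0(L_0^n)\otimes H^0(\Omega)\to H^0(L_0^n\otimes\Omega)
$$
is onto. Since $g\geq 1$, the bundle $\Omega$ is generated by two sections over $\bar k$. They give an exact sequence
$$
0\to L_0^n\otimes\Omega^{-1}\to L_0^n\oplus L_0^n\to L_0^n\otimes\Omega\to 0.
$$
We have $nd>2(2g-2)$, hence $H^1(L_0^n\otimes\Omega^{-1})=0$.
\end{proof}
\end{proposition}

\section{A lattice in the Frobenius pullback}\label{section-lattice}

\subsection{}\label{subsection-gluing}
In this section $m$ is a power of $p$, and we fix $\omega\in V\setminus pV$. We shrink the $U_i$ so that each zero of $\omega$ on $X_0$ lies in only one of them. For $i\neq j$, the form $\omega$ then generates $\Omega^1$ on $U_{ij}$, and we let $\partial$ be the dual derivation.

Set $\delta=\phi_i^*t-\phi_j^*t$ and
$$
\tau_{ij}=\sum_{n\geq 1}\frac{\delta^n}{n!}\,\phi_j^*\big(\partial_t^{n-1}(\omega/dt)\big),
$$
the integral of $\omega$ from $\phi_j$ to $\phi_i$. Since $p$ is odd, we have $\tau_{ij}=ph_{ij}$ with $h_{ij}\equiv\kappa_{ij}\cdot\omega^p$ modulo $p$. We can rewrite the Taylor series \eqref{equation-taylor} with $\tau_{ij}$ and $\partial$ in place of $\delta$ and $\partial_t$. Indeed, this is a change of parameter in the ring of divided power series in $\delta$, and such series converge at multiples of $p$. Therefore $F(\mc{T})$ is glued from the $\OO_{U_i}\otimes T^{\sigma}$ by left multiplication with
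\begin{equation}\label{equation-gluing}
g_{ij}=1+\sum_{n\geq b\geq 1}h_{ij}^n\cdot\phi_j^*\Big(\frac{p^n}{n!}Y_{n,b}\Big),
\end{equation}
where $Y_{n,b}\in\OO(U_{ij})\otimes T$ is the part of degree $b$ of $\nabla_{\partial}^n(1)$. For $\eta_1,\dots,\eta_b\in V$ and $f_l=\eta_l/\omega$, expanding $\nabla_\partial^n$ gives
\begin{equation}\label{equation-Y}
(\eta_1\otimes\dots\otimes\eta_b)(Y_{n,b})=\sum_{e_1+\dots+e_b=n-b}\partial^{e_1}(f_1\,\partial^{e_2}(f_2\cdots\partial^{e_b}(f_b)\cdots)).
\end{equation}
In particular, $v(Y_{m,m})=\mu(v)/\omega^m$ for all $v\in V^{\otimes m}$.

\begin{definition}\label{definition-monomial}
A \emph{coefficient} of $Y_{n,b}$ is an element $(\ell\otimes\id)(Y_{n,b})\in T$, where $i\neq j$ and $\ell:\OO(U_{ij})\to W$ is $W$-linear. A \emph{monomial} is a product
\begin{equation}\label{equation-monomial}
y=\frac{p^{n_1}}{n_1!}y_1\cdots\frac{p^{n_r}}{n_r!}y_r,
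\end{equation}
where $r\geq 1$ and $y_l$ is a coefficient of $Y_{n_l,b_l}$, with $n_l\geq b_l\geq 1$. It is \emph{principal} if $r=1$ and $n_1=b_1=m$. We let $R\subset T$ be the $W$-subalgebra spanned by $1$ and the monomials.
\end{definition}

\subsection{}\label{subsection-R}
The $W$-module $\OO(U_{ij})$ is complete and torsion free, so finitely many of its elements always lie in a free direct summand of finite rank. Hence $\frac{p^n}{n!}Y_{n,b}\in\OO(U_{ij})\otimes R$. The map $\eta\mapsto\eta/\omega$ is injective modulo $p$, so the coefficients of $Y_{1,1}$ span $V^{\vee}$. Thus $R$ contains $pV^{\vee}$, and therefore $p^mT$.

It follows that $g_{ij}$ is a unit of $\OO(U_{ij})\otimes R^{\sigma}$. The connection form $\phi_i^*\theta$ is divisible by $p$, so it has values in $R^{\sigma}$ too. Consequently the $\OO_{U_i}\otimes R^{\sigma}$ glue to a connection
$$
\mc{R}\subset F(\mc{T}).
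$$
The filtration of $R$ by the ideals $R\cap T_{\geq l}$ has free graded pieces, on which the gluing and the connection are trivial. So $\mc{R}$ belongs to $\hat{\mc{U}}_m$, and $\Lambda_m\cdot 1\subset R^{\sigma}$. In view of \eqref{equation-phi}, we obtain
\begin{equation}\label{equation-bound}
\varphi(v)\in v(R)\cdot H_m\qquad\text{for all $v\in V^{\otimes m}$.}
\end{equation}

\subsection{}\label{subsection-divided}
For $v\in V^{\otimes m}$ we set $\tilde v=\frac{m!}{p^m}v$. This form vanishes on $1$ and on the monomials of degree other than $m$. For a monomial \eqref{equation-monomial} of degree $b_1+\dots+b_r=m$, we have
$$
\tilde v(y)=c\cdot v(y_1\cdots y_r),\qquad c=\frac{p^e\,m!}{n_1!\cdots n_r!},\qquad e=\sum_l(n_l-b_l).
$$
Let $S(n)$ be the sum of the digits of $n$ in base $p$. Legendre's formula $\ord(n!)=(n-S(n))/(p-1)$ and $S(m)=1$ yield
\begin{equation}\label{equation-ord-c}
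\ord(c)=\frac{(p-2)e+S(n_1)+\dots+S(n_r)-1}{p-1}.
\end{equation}
Hence $\ord(c)\geq e/2$, and $\ord(c)\geq 1$ unless $y$ is principal. By \eqref{equation-bound}, we may define the \emph{divided Frobenius}
$$
\varphi_m=\frac{m!}{p^m}\varphi:V^{\otimes m}\to H_m.
$$

\begin{proposition}\label{proposition-leading}
Let $v\in V^{\otimes m}$ and $\nu\geq 0$. Suppose that $\mu(v)=p^{\nu}s$ with $s\in H^0(X,L^m)$, and that $\tilde v(y)\in p^{\nu+1}W$ for every non-principal monomial $y$. Then $\varphi_m(v)\in p^{\nu}H_m$. If $\kappa^{m/p}s\neq 0$ in $H^1(X_0,\OO_{X_0})$, then $\varphi_m(v)\notin p^{\nu+1}H_m$.
\begin{proof}
On a principal monomial, $\tilde v$ takes a value $p^{\nu}\ell(s/\omega^m)$. So $\tilde v(R)\subset p^{\nu}W$, and the first assertion follows from \eqref{equation-bound}.

The reduction $\bar v:R\to k$ of $p^{-\nu}\tilde v$ kills $1$ and all products of two monomials. Denoting by $y(0)$ the constant term of $y$, we thus have a ring homomorphism
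$$
R\to k[\epsilon]/(\epsilon^2),\qquad y\mapsto y(0)+\bar v(y)\epsilon.
$$
Its twist by $\sigma$ gives a horizontal map from $\mc{R}$ to a connection $\mc{N}$ of rank $2$ on $X_0$. Since $\bar v$ kills $pV^{\vee}$, the restriction of $\mc{N}$ to $U_i$ is $\OO\oplus\OO\epsilon$ with the trivial connection. Of the sum in \eqref{equation-gluing}, only the term $n=b=m$ survives. So $\mc{N}$ is glued by
$$
1+h_{ij}^m\,(s/\omega^m)^p\,\epsilon=1+(\kappa_{ij}^{m/p}s)^p\,\epsilon.
$$

Suppose that $\varphi_m(v)\in p^{\nu+1}H_m$. By \eqref{equation-phi}, the image of $\Lambda_m\cdot 1$ in $x_0^*\mc{N}$ is the line $k\cdot 1$. Lemma \ref{lemma-splitting} provides a global horizontal section of $\mc{N}$, of the form $1+u_i\epsilon$ on $U_i$. We have $du_i=0$, so $u_i=(u_i')^p$ for a regular function $u_i'$. Then $\kappa_{ij}^{m/p}s=u_j'-u_i'$ is a coboundary.
\end{proof}
\end{proposition}

\begin{remark}
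For $\nu=0$ the hypotheses hold for every $v$. Under Condition \ref{condition-curve}, Proposition \ref{proposition-nondegenerate} with $b=0$ then shows that $\varphi_m$ is not divisible by $p$. So the divisibility of $\varphi$ on $V^{\otimes m}$ by $p^{[m]}=(p^m/m!)$ cannot be improved for any such curve.
\end{remark}

\section{Proof of the main theorems}\label{section-main}

\subsection{}\label{subsection-parameters}
Modulo $p$, the divided Frobenius only depends on the product of the forms. Modulo higher powers of $p$, the derivatives in \eqref{equation-Y} and the monomials with several factors interfere. We suppress both by placing the forms at distance $p^N$ from each other.

Let $N,a\geq 1$, and let $m$ be a power of $p$. We consider two cases:
\begin{itemize}
\item[(A)] $q=p^N$ and $m>aq^2$;
\item[(B)] $N=q=1$ and $m=p>2a+1$.
\end{itemize}
In both cases $2aq<m-m/p$. For $\omega\in V$, we define a linear map $V^{\otimes a}\to V^{\otimes aq}$, $Q\mapsto Q_{\omega}$, by
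$$
\eta_1\otimes\dots\otimes\eta_a\mapsto\omega^{\otimes(q-1)}\otimes\eta_1\otimes\dots\otimes\omega^{\otimes(q-1)}\otimes\eta_a.
$$

\begin{lemma}\label{lemma-spacing}
Let $\omega\in V\setminus pV$, $w\in V^{\otimes(m-aq)}$ and $Q\in V^{\otimes a}$, and set $v=Q_{\omega}\otimes w$. If $\mu(Q)$ is divisible by $p^{\nu}$, then
$$
\ord(\tilde v(y))\geq\min(\nu+1,N)
$$
for every non-principal monomial $y$ attached to $\omega$.
\begin{proof}
Case (B) follows from \eqref{equation-ord-c}, so we assume (A). We may suppose that $w$ is a pure tensor and that $y$ has degree $m$, and we use the notation of Section \ref{subsection-divided}. The degrees $b_1,\dots,b_r$ cut the positions $1,\dots,m$ into consecutive blocks. The factors of $Q$ occupy the positions $q,2q,\dots,aq$.

Suppose first that these positions do not lie in a single block. Then $\beta=b_1+\dots+b_l$ satisfies $q\leq\beta<aq$ for some $l$. We claim that $\ord(c)\geq N$. If $e\geq q$, then $\ord(c)\geq q/2\geq N$. If $e<q$, then $n'=n_{l+1}+\dots+n_r$ lies between $m-\beta$ and $m-\beta+e$, so that
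$$
m-m/p^N<n'<m.
$$
The $N$ leading digits of $n'$ are therefore equal to $p-1$. Since $S$ is subadditive, we get
$$
S(n_1)+\dots+S(n_r)\geq S(n_1)+S(n')\geq 1+(p-1)N,
$$
and the claim follows from \eqref{equation-ord-c}.

Now suppose that $q,2q,\dots,aq$ all lie in the $l$-th block. Then $v=v_1\otimes\dots\otimes v_r$ according to the blocks, and $\tilde v(y)$ is a multiple of $c\cdot\ell(v_l(Y_{n_l,b_l}))$ for some linear form $\ell$. We expand $v_l(Y_{n_l,b_l})$ by \eqref{equation-Y}. Between two consecutive factors of $Q$, all the functions $f$ are equal to $\omega/\omega=1$. The $q$ exponents of $\partial$ found there only matter through their sum $j$, and each $j\geq 1$ occurs
$$
\binom{q+j-1}{j}=\frac{q}{j}\binom{q+j-1}{j-1}
$$
times. Since $\ord(j)\leq j/2\leq e/2\leq\ord(c)$, the product of this number with $c$ is divisible by $p^N$. Modulo $p^N$ we are left with the terms in which no $\partial$ stands between two factors of $Q$. In these terms $Q$ only enters through the function $\mu(Q)/\omega^a$, which is divisible by $p^{\nu}$. Finally, $p$ divides $c$, because $y$ is not principal.
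\end{proof}
\end{lemma}

\begin{thm}\label{thm-equations}
Assume Condition \ref{condition-curve}, and let $N,a,q,m$ be as in {\rm (A)} or {\rm (B)}. For $Q\in V^{\otimes a}$, the following are equivalent.
\begin{enumerate}
\item $\mu(Q)\in p^NH^0(X,L^a)$.
\item $\varphi_m(Q_{\omega}\otimes w)\in p^NH_m$ for all $\omega\in V\setminus pV$ and all $w\in V^{\otimes(m-aq)}$.
\end{enumerate}
\begin{proof}
For $v=Q_{\omega}\otimes w$ we have $\mu(v)=\mu(Q)\,\omega^{a(q-1)}\mu(w)$. Assume (1). Then $\tilde v$ is divisible by $p^N$ on the principal monomials, and by Lemma \ref{lemma-spacing} on all the others. So (2) follows from \eqref{equation-bound}.

If (1) fails, write $\mu(Q)=p^{\nu}s$, where $\nu<N$ and $s$ is non-zero on $X_0$. Fix any $\omega\in V\setminus pV$. Proposition \ref{proposition-nondegenerate}, applied to the section $s\,\omega^{a(q-1)}$ of $L_0^{aq}$, gives $w$ such that
$$
\kappa^{m/p}\,s\,\omega^{a(q-1)}\mu(w)\neq 0.
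$$
By Lemma \ref{lemma-spacing}, Proposition \ref{proposition-leading} applies to $v=Q_\omega\otimes w$. It shows that $\varphi_m(v)\notin p^{\nu+1}H_m$, so (2) fails.
\end{proof}
\end{thm}

\begin{definition}\label{definition-isomorphism}
Let $(X',D',x')$ be a second triple as in Section \ref{subsection-setup}, and let $m$ be a power of $p$. An \emph{isomorphism of fundamental groups of length $m$ modulo $p^N$} is an isomorphism of augmented $W_N$-algebras
$$
\alpha:\Lambda_m/p^N\to\Lambda_m'/p^N,
$$
whose dual $\alpha^{\vee}:H'_m/p^N\to H_m/p^N$ maps $V'/p^N$ onto $V/p^N$, maps $V'^{\otimes m}/p^N$ onto $V^{\otimes m}/p^N$, and commutes with the divided Frobenius maps on these last modules.
\end{definition}

\begin{thm}\label{thm-torelli}
Suppose that $(X,D)$ and $(X',D')$ satisfy Condition \ref{condition-curve}. Let $m$ be a power of $p$ with $m>4p^{2N}$, or let $N=1$ and $m=p\geq 11$. Let $\alpha$ be an isomorphism of fundamental groups of length $m$ modulo $p^N$, and let $\beta:V'/p^N\to V/p^N$ be the restriction of $\alpha^{\vee}$. Then the isomorphism of projective spaces defined by $\beta$ restricts to an isomorphism
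$$
X\otimes_WW_N\xrightarrow{\cong}X'\otimes_WW_N.
$$
If $\beta$ identifies the submodules of holomorphic forms, then this isomorphism maps $D$ onto $D'$.
\begin{proof}
Since $I\to V^{\vee}$ is onto, \eqref{equation-top-degree} shows that an element of $V^{\otimes m}/p^N$ is determined by its values on products of $m$ elements of $I$. As $\alpha$ is multiplicative, the same formula shows that $\alpha^{\vee}$ equals $\beta^{\otimes m}$ on $V'^{\otimes m}/p^N$. Condition (2) of Theorem \ref{thm-equations} only depends on $Q,\omega,w$ modulo $p^N$, so it is preserved by $\beta$. Taking $a=4$, we conclude that $\beta$ identifies the quartics that vanish on $X'\otimes W_N$ with those that vanish on $X\otimes W_N$.

These quartics cut out the curves. Indeed, let $\mc{J}$ be the ideal sheaf of $X_0$ in projective space. We have $H^1(\mc{J}(3))=0$ by the surjectivity of $\mu$, and $H^2(\mc{J}(2))=H^1(L_0^2)=0$. Thus $\mc{J}$ is $4$-regular, and $\mc{J}(4)$ is generated by global sections. These sections lift to quartics vanishing on $X$, again because $\mu$ is onto. By flatness and Nakayama's lemma, the lifts generate the ideal sheaf of $X$. The same applies to $X'$.

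For the last assertion, note that $\Omega^1_{X/W}$ is generated by global sections. Hence $D$ is the base scheme of $H^0(X,\Omega^1_{X/W})\subset H^0(X,L)$.
\end{proof}
\end{thm}

\section{Application to $p$-adic multiple zeta values}\label{section-mzv}

\subsection{}\label{subsection-associator}
Let $k=\F_p$, $X=\PP^1$ and $D=\{0,1,\infty\}$. Here $H^1(\OO)=0$, and we will find the leading terms by trivializing the Frobenius pullback. We work with power series in two non-commuting variables $A,B$ of degree $1$, and with the pro-object $\mc{T}$ given by the connection
$$
d-\vartheta(z)\,dz,\qquad\vartheta(z)=\frac{A}{z}+\frac{B}{z-1}.
$$
Let $\gamma$ be the Frobenius invariant path between the standard tangential base points at $0$ and $1$ \cite[Theorem~4.3]{Ch}. By \cite[\S5.4]{Ch}, $\Phi=\gamma_{\mc{T}}(1)$ is Furusho's $p$-adic associator \cite{F}. Its coefficient at $A^{k_l-1}B\cdots A^{k_1-1}B$ is $(-1)^l\zeta_p(k_1,\dots,k_l)$, and it belongs to the ring $\mc{P}$ of series whose coefficients in degree $n$ lie in $p^{[n]}$.

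For $n\geq 1$, let $\mc{I}_n\subset p^{[n]}$ be the ideal generated by the $\zeta_p(k_1,\dots,k_l)$ of weight $k_1+\dots+k_l=n$, and set $\mc{I}_0=\Z_p$. The series $\Phi$ is group-like and has no terms of degree $1$. The shuffle relations therefore express all its coefficients of degree $n$ as integral combinations of these values, and they give
\begin{equation}\label{equation-shuffle}
\mc{I}_n\cdot\mc{I}_{n'}\subset\mc{I}_{n+n'},\qquad\frac{\zeta_p(p)^j}{j!}\in\mc{I}_{pj}.
\end{equation}
For the second statement, recall that the $j$-th shuffle power of a non-empty word is divisible by $j!$.

We call $n$ a \emph{jump} if $p^{[n+1]}\neq p^{[n]}$. Then $p^{[n]}$ is generated by $p^n/n!$, and $n\not\equiv-1$ modulo $p$. The numbers $0,1,\dots,p-2$ and $p$ are jumps.

\subsection{}\label{subsection-factorization}
We cover $\hat{\PP}^1$ by $U_0=\hat{\PP}^1\setminus\{1\}$ and $U_1=\hat{\PP}^1\setminus\{0\}$, with $\phi_0^*z=z^p$ and $\phi_1^*(1-z)=(1-z)^p$. For these lifts, the Frobenius structures of the two tangential fibre functors are the obvious identifications \cite[\S3.5]{Ch}. We have $\phi_1^*z-\phi_0^*z=ph(z)$, where $h$ is a polynomial of degree $p-1$ and $h\equiv\sum_{0<j<p}z^j/j$ modulo $p$.

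Let $t$ be a variable with divided powers $t^{[n]}$, let $Y_n(z)=\nabla_{\partial_z}^n(1)$, and set
$$
g=\sum_{n\geq 0}t^{[n]}\,h(z)^n\,Y_n(z^p).
$$
Since $Y_n$ vanishes to order $n$ at $\infty$, the coefficients of $g$ lie in $\OO(U_0\cap U_1)$. By \eqref{equation-taylor}, the gluing $\phi_1^*\mc{T}\to\phi_0^*\mc{T}$ is left multiplication by $g_{\mid t=p}$.

Every function on $U_0\cap U_1$ is uniquely the sum of a function on $U_1$ and a function on $U_0$ that vanishes at $0$. By induction on the power of $t$, there are unique series $g_0,g_1$ with constant term $1$ in $t$, regular on $U_0$ and $U_1$ respectively, such that
\begin{equation}\label{equation-birkhoff}
g_0\,g=g_1,\qquad g_0(0)=1.
\end{equation}
We set $\Psi=g_1(1)^{-1}$. In each of $g,g_0,g_1,\Psi$, the coefficient of $t^{[n]}$ is an integral polynomial of degree at most $n$ in $A,B$. Keeping only its part of degree $n$, and reducing modulo $p$, is a ring homomorphism on such series. We denote it by a bar, and write $\bar\Psi=\sum_nt^{[n]}\bar\Psi_n$.

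\begin{lemma}\label{lemma-Phi-Psi}
If $n$ is a jump and $\Phi_n$ is the part of degree $n$ of $\Phi$, then $\frac{n!}{p^n}\Phi_n\equiv\bar\Psi_n$ modulo $p$.
\begin{proof}
Put $t=p$, so that $\Psi\in\mc{P}$. Then $g_0$ and $g_1$ trivialize the bundle underlying $F(\mc{T})$. In this trivialization the connection form is a global logarithmic form. Computing its residues at $0$ and $1$, we find that the connection is
\begin{equation}\label{equation-trivialized}
d-\Big(\frac{pA}{z}+\frac{p\Psi^{-1}B\Psi}{z-1}\Big)dz.
\end{equation}
By naturality, $\gamma$ maps $1$ to $\Phi(pA,p\Psi^{-1}B\Psi)$ for this connection. By Frobenius invariance, it maps $1$ to $g_1(1)\Phi$. Hence
$$
\Phi=\Psi\cdot\Phi(pA,p\Psi^{-1}B\Psi).
$$
Both arguments on the right lie in $\mc{P}$, and the coefficients of $\Phi-1$ are divisible by $p$. So $\Phi\equiv\Psi$ modulo $p\mc{P}$. Finally, the terms $t^{[j]}$ with $j>n$ contribute elements of $p^{[n+1]}\subset p\cdot p^{[n]}$.
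\end{proof}
\end{lemma}

\begin{proposition}\label{proposition-periodicity}
If $0\leq r<p$ and $\bar\Psi_r=0$, then $\bar\Psi_{pj+r}=0$ for all $j\geq 0$. Moreover, $\ord(\zeta_p(p))=p-1$.
\begin{proof}
We work modulo $p$. The $t^{[r]}$ with $r<p$ span a subring, and so do the $t^{[pj]}$. We have $t^{[pj+r]}=t^{[r]}t^{[pj]}$ and $h(z)^p=h(z^p)$. The part of degree $n$ of $Y_n$ is $(-\vartheta)^n$. Therefore $\bar g=f(A,B;z)\,u(z^p)$, where
$$
f(A,B;z)=\sum_{r<p}t^{[r]}\big(-h(z)\vartheta(z^p)\big)^r,\qquad u(z)=\sum_{j\geq 0}t^{[pj]}\big(-h(z)\vartheta(z)^p\big)^j.
$$
Factor $f_0f=f_1$ and $u_0u=u_1$ as in \eqref{equation-birkhoff}. Then $f_0,f_1$ only involve the $t^{[r]}$ with $r<p$, and $u_0,u_1$ only involve the $t^{[pj]}$.

Since $u$ commutes with $\vartheta$, we have $u_0\vartheta u_0^{-1}=u_1\vartheta u_1^{-1}$. This function has at most simple poles at $0$ and $1$, no other poles, and it vanishes at $\infty$. So it equals $A/z+B'/(z-1)$, where $B'=u_1(1)Bu_1(1)^{-1}$. It follows that
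$$
f_0(A,B';z)\,u_0(z^p)\,\bar g=f_0(A,B';z)\,f(A,B';z)\,u_1(z^p)=f_1(A,B';z)\,u_1(z^p).
$$
By uniqueness, the right hand side is $\bar g_1$. Comparing the terms below $t^{[p]}$, we see that $f_1(A,B;1)^{-1}=\sum_{r<p}t^{[r]}\bar\Psi_r$. Thus
$$
\bar\Psi=u_1(1)^{-1}\sum_{r<p}t^{[r]}\,\bar\Psi_r(A,B'),
$$
which proves the first assertion.

The coefficient of $t^{[p]}A^{p-1}B$ in $u$ is $-h(z)z^{1-p}/(z-1)$. It is regular on $U_1$, with value $-h'(1)=1$ at $z=1$. So the coefficient of $A^{p-1}B$ in $\bar\Psi_p$ is $-1$, and Lemma \ref{lemma-Phi-Psi} gives the second assertion.
\end{proof}
\end{proposition}

\subsection{}
It remains to study the weights below $p$. For an index $\mathbf{k}=(k_1,\dots,k_l)$ of weight $|\mathbf{k}|$, we set
$$
{\rm Li}_{\mathbf{k}}(z)=\sum_{0<n_1<\dots<n_l<p}\frac{z^{n_l}}{n_1^{k_1}\cdots n_l^{k_l}}\in\F_p[z],\qquad{\rm Li}_{\emptyset}=1.
$$
The value ${\rm Li}_{\mathbf{k}}(1)$ is a multiple harmonic sum modulo $p$. The next lemma is a weak form of the relation between these sums and $p$-adic multiple zeta values due to Akagi--Hirose--Yasuda and Jarossay \cite{AHY,J}. We include a proof in our normalization, using the differential equation as in \cite{U,J}.

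\begin{lemma}\label{lemma-harmonic}
Let $1\leq r\leq p-2$. If ${\rm Li}_{\mathbf{k}}(1)\neq 0$ for some $\mathbf{k}$ of weight $r$, then $\mc{I}_r=(p^r)$.
\begin{proof}
Put $t=p$, and discard all terms of degree $\geq p$ in $A,B$. Since $p^{[n]}=(p^n)$ for $n<p$, we may substitute $A/p,B/p$ for $A,B$ in $g_0$ and $\Psi$, and reduce modulo $p$. Call the results $G=\sum_jc_jz^j$ and $\psi$, and set $C=\psi^{-1}B\psi$. The series $g_0$ carries the connection of $\phi_0^*\mc{T}$ to \eqref{equation-trivialized}, so that
$$
z\frac{dG}{dz}=[A,G]-\frac{z}{1-z}\,CG+\frac{z^p}{1-z^p}\,GB.
$$
Let $\rho$ be the automorphism with $\rho(A)=A$ and $\rho(B)=C$, and set $b_j=\rho^{-1}(c_j)$. Then $b_0=1$, and the coefficients of $z^j$, for $0<j<p$, and of $z^p$ give
$$
jb_j=[A,b_j]-B\sum_{i<j}b_i,\qquad\rho^{-1}(B)=B\sum_{i<p}b_i-[A,b_p].
$$
By the first equation, the word $M=A^{k_l-1}B\cdots A^{k_1-1}B$ has the coefficient $(-1)^l{\rm Li}_{\mathbf{k}}(1)$ in $\sum_{i<p}b_i$. By the second, this is also the coefficient of $BM$ in $\rho^{-1}(B)$. So $\rho^{-1}(B)$ has a non-zero term of degree $r+1$.

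Let $\Sigma$ be the set of $1\leq n\leq p-2$ such that $\psi$ has a non-zero term of degree $n$. By Lemma \ref{lemma-Phi-Psi}, $\mc{I}_n=(p^n)$ for $n\in\Sigma$. The operator $\id-\rho$ only raises degrees by sums of elements of $\Sigma$, and $\rho^{-1}=\sum_i(\id-\rho)^i$. Hence $r$ is such a sum, and we conclude with \eqref{equation-shuffle}.
\end{proof}
\end{lemma}

For the next lemma we lower the weight by differentiating. Operators of this kind are familiar from Pad\'e approximation, and from bounds for the zeros of Coleman functions \cite{Bet}.

\begin{lemma}\label{lemma-orders}
Let $n\geq 1$ and $j\geq 0$ satisfy $2^jn\leq p$. For $|\mathbf{k}|\leq j$, let $P_{\mathbf{k}}\in\F_p[z]$ have degree less than $n$. If $\sum_{\mathbf{k}}P_{\mathbf{k}}{\rm Li}_{\mathbf{k}}$ is divisible by $z^{2^jn}$, then all $P_{\mathbf{k}}$ vanish.
\begin{proof}
The case $j=0$ is clear, and we proceed by induction. The operator $\Delta=z^n(1-z)^n(d/dz)^n$ does not lower the order at $0$. Each differentiation of a multiple polylogarithm lowers the weight and produces a factor $1/z$ or $1/(1-z)$. By the Leibniz rule,
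$$
\Delta\Big(\sum_{|\mathbf{k}|\leq j}P_{\mathbf{k}}{\rm Li}_{\mathbf{k}}\Big)\equiv\sum_{|\mathbf{k}|\leq j-1}P^*_{\mathbf{k}}{\rm Li}_{\mathbf{k}}\pmod{z^p},
$$
with polynomials $P^*_{\mathbf{k}}$ of degree less than $2n$. They vanish by the case $(2n,j-1)$. For $|\mathbf{k}|=j-1$, we have
$$
P^*_{\mathbf{k}}=\Delta\big(P_{\mathbf{k}^+}\log z-P_{(\mathbf{k},1)}\log(1-z)\big).
$$
Here $\mathbf{k}^+$ is obtained by raising the last entry of $\mathbf{k}$ by one, and the first term is absent for $\mathbf{k}=\emptyset$. Now
$$
(d/dz)^n(z^i\log z)=\pm\,i!\,(n-1-i)!\,z^{i-n}\qquad(0\leq i<n),
$$
and the constants are units modulo $p$. The analogous formula holds at $1$. Looking at the poles at $0$ and $1$, we get $P_{\mathbf{k}^+}=P_{(\mathbf{k},1)}=0$. So all $P_{\mathbf{k}}$ of weight $j$ vanish, and the case $(2n,j-1)$ applies to the remaining ones.
\end{proof}
\end{lemma}

\begin{proposition}\label{proposition-nonvanishing}
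For every $r\geq 4\lfloor\log_2p\rfloor$ there is an index $\mathbf{k}$ of weight $r$ such that ${\rm Li}_{\mathbf{k}}(1)\neq 0$.
\begin{proof}
For $r\geq 1$, let $O_r\subset[1,p-1]$ be the set of orders at $0$ of the non-zero linear combinations of the ${\rm Li}_{\mathbf{k}}$ of weight $r$. Integration against $dz/z$ shows that $O_r\subset O_{r+1}$. The shuffle product shows that $O_{r+r'}$ contains the elements of $O_r+O_{r'}$ that are less than $p$.

Set $J=\lfloor\log_2p\rfloor$. For $1\leq j\leq J$, Lemma \ref{lemma-orders} with $n=1$ shows that $O_j$ consists of $2^{j-1}$ elements of $[1,2^j-1]$. Given $1\leq y<p$, we take $j=\lfloor\log_2(y+1)\rfloor$ and find that $O_J$ has more than $y/4$ elements in $[1,y]$. Hence $\{0\}\cup O_J\cup\{p,p+1,\dots\}$ has Schnirelmann density at least $1/4$.

By Mann's theorem \cite{Man}, the density of a sum of sets containing $0$ is at least the sum of their densities, or is $1$. So $p-1$ is a sum of at most four elements of $O_J$, and $p-1\in O_r$ for $r\geq 4J$. This means that $z^{p-1}$ is a linear combination of the ${\rm Li}_{\mathbf{k}}$ of weight $r$. Now evaluate at $z=1$.
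\end{proof}
\end{proposition}

\begin{thm}\label{thm-mzv}
Let $p$ be an odd prime. Suppose that $p^{[n+1]}\neq p^{[n]}$, and write $n=pj+r$ with $0\leq r<p$. Then
$$
\mc{I}_n=p^{[n]}\quad\Longleftrightarrow\quad\mc{I}_r=(p^r).
$$
These equalities hold if $r=0$ or $r\geq 4\lfloor\log_2p\rfloor$. They fail if $r\in\{1,2,4\}$.
\begin{proof}
We have $r\leq p-2$, so $r$ is a jump. If $\mc{I}_r\neq(p^r)$, then $\bar\Psi_r=0$ by Lemma \ref{lemma-Phi-Psi}. Proposition \ref{proposition-periodicity} gives $\bar\Psi_n=0$, and therefore $\mc{I}_n\neq p^{[n]}$. If $\mc{I}_r=(p^r)$, then $\mc{I}_n$ contains $p^r\zeta_p(p)^j/j!$ by \eqref{equation-shuffle}. This element has valuation
$$
r+j(p-1)-\ord(j!)=n-\ord(n!),
$$
so it generates $p^{[n]}$.

The case $r=0$ is trivial, and the case $r\geq 4\lfloor\log_2p\rfloor$ follows from Proposition \ref{proposition-nonvanishing} and Lemma \ref{lemma-harmonic}. Finally, $\mc{I}_1=\mc{I}_2=\mc{I}_4=0$, because $\zeta_p(2)=0$ \cite{F} and the values of weight $4$ are rational multiples of $\zeta_p(2)^2$ by the regularized double shuffle relations \cite{FJ}.
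\end{proof}
\end{thm}

\end{document}
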